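\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Thm}{Theorem}

\def\<{\langle}
\def\>{\rangle}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\N{\mathbb{N}}
\def\G{\Gamma}
\def\L{\Lambda}
\def\cQ{\mathcal{Q}}
\def\K{\mathcal{K}}
\def\M{\mathfrak{M}}
\def\ov{\overline}

\title{Tarski's Problem for Subdirect Products of Free Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle
\begin{abstract}
Let $F$ be a non-abelian free group of finite rank and $\phi:F\to Q$ an
epimorphism with non-trivial kernel. We prove that the first-order theory of
$(F,\phi)$ depends only on $Q$, even if every relation on $Q$ is added to the
language. As an application, we classify the centreless finitely presented
subgroups of direct products of free groups up to elementary equivalence.
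\end{abstract}

Limit groups are central to two bodies of work. One is the solution of
Tarski's problem by Z.~Sela \cite{S6} and by O.~Kharlampovich and A.~Myasnikov
\cite{KM}: all non-abelian free groups satisfy the same first-order sentences.
The other is the study of subgroups of direct products \cite{BH,BHMS1,BHMS2}.

A subgroup $S\subset\G_1\times\dots\times\G_n$ is a {\em full subdirect
product} if it projects onto each factor and each $L_i=S\cap\G_i$ is
non-trivial. M.~Bridson and J.~Howie \cite{BH} showed that, for a non-abelian
limit group $\G_i$, the normal subgroup $L_i$ is finitely generated only when
$Q_i=\G_i/L_i$ is finite. Infinite quotients give a rich supply of examples,
even when the factors are free. The groups of Stallings \cite{St1} and Bieri
\cite{Bi} have $Q_i=\Z$, and in Mihailova's fibre products \cite{Mi} the
quotient is an arbitrary finitely presented group. If $S$ is itself finitely
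presented, then the $Q_i$ are virtually nilpotent \cite{BM,BHMS2}.

Our aim is to solve Tarski's problem for subdirect products of free groups.
The maps $\G_i\to Q_i$ are interpretable in $S$, so one has to understand a
free group {\em together with a quotient map}. The extensions of Tarski's
problem to free products \cite{S10} and graph products \cite{CKN} do not cover
such structures, and they behave differently from pure free groups: with the
abelianisation map in the language, even the solvability of equations is
undecidable \cite{CG}.

Given a homomorphism $\phi:F\to Q$ and a set $\cQ\supset Q$, write
$(F,\phi,\cQ)$ for the two-sorted structure consisting of the group $F$, the
set $\cQ$, the map $\phi$, and a predicate for {\em every} subset of every
finite power of $\cQ$.

\begin{Thm}\label{main}
Let $F$ be a non-abelian free group of finite rank and $\phi:F\to Q$ an
epimorphism with non-trivial kernel. Let $F'$ be a countable free group and
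$\phi^+:F\ast F'\to Q$ any extension of $\phi$. Then $(F,\phi,\cQ)$ is an
elementary substructure of $(F\ast F',\phi^+,\cQ)$.
\end{Thm}

In particular, any two such epimorphisms onto $Q$ give elementarily equivalent
structures. The hypothesis on the kernel is needed, because injectivity is a
first-order property. For $Q=1$ this is the elementary embedding theorem of
Sela and Kharlampovich--Myasnikov. We do not use their work, so we also obtain
a short new proof of that theorem.

\begin{Thm}\label{ext}
Let $F$ and $F'$ be as above and let $H$ be any group. Suppose that
$S\subset F\times H$ projects onto $F$ and that $S\cap F\neq1$. Then $S$ is an
elementary subgroup of its preimage in $(F\ast F')\times H$ under any
retraction $F\ast F'\to F$.

Consequently, every non-abelian finitely generated subgroup of a direct product
of finitely many free groups has infinitely many pairwise non-isomorphic
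finitely generated elementary extensions.
\end{Thm}

The {\em quotient data} of a full subdirect product $S$ are the groups $Q_i$
and the subgroup
$$\ov S=S/(L_1\times\dots\times L_n)\subset Q_1\times\dots\times Q_n .$$
An isomorphism of data is a bijection of the index sets, with isomorphisms of
the corresponding $Q_i$ that match the subgroups $\ov S$.

\begin{Thm}\label{class}
Let $S$ and $S'$ be full subdirect products of non-abelian free groups of
finite rank. If their quotient data are isomorphic, then $S$ and $S'$ are
elementarily equivalent. The converse holds in each of the following cases:
\begin{enumerate}
\item[(i)] $S$ and $S'$ are finitely presented;
\item[(ii)] $S$ and $S'$ are fibre products of two free groups over finitely
presented groups $Q$ and $Q'$, and $Q$ is Hopfian.
\end{enumerate}
\end{Thm}

Every non-trivial, centreless, finitely generated subgroup of a direct product
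of finitely many free groups is such a subdirect product. So (i) classifies the
finitely presented ones, by virtually nilpotent data. For example, consider the
kernels of the maps $F_{r_1}\times\dots\times F_{r_n}\to\Z^d$ that are onto on
each factor, with $n,r_i\ge2$. Two of these are elementarily equivalent exactly
when they have the same $n$ and $d$. In case (ii), the theory of the fibre
product determines $Q$ up to isomorphism and records nothing else. We do not
treat factors that are general limit groups.

The proof of Theorem \ref{main} begins by replacing each power of one generator
by a letter of its own. Lifting solutions of equations by means of such markers
goes back to Merzlyakov \cite{Me}. The difficulty lies in alternations of
quantifiers, for which Sela uses uniform bounds on rigid and solid solutions
\cite{S3}. Here that role is played by a dimension count, which rests on
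A.~Jaikin-Zapirain's theorem that free groups are $L^2$-subgroup rigid
\cite{JZ}. The count finds edges of a Stallings graph that are crossed only
once; it is similar in spirit to the dependence theorem of Louder and Wilton
\cite{LW}.

In section \ref{closed} we extract what we need from \cite{JZ}. In section
\ref{frames} we reduce Theorem \ref{main} to an approximation theorem, which is
proved in sections \ref{peel} and \ref{approx}. Theorems \ref{ext} and
\ref{class} are proved in sections \ref{sub} and \ref{rec}.

\section{Closed subgroups of free groups}\label{closed}

Let $\Phi$ be a countable free group with a fixed basis. For a finitely
generated subgroup $C$, let $\G(C)$ be its Stallings graph \cite{St2}; the
vertices are certain right cosets of $C$. The {\em nodes} of $\G(C)$ are the
base vertex and the vertices of valence at least $3$. They cut the graph into
{\em arcs}, whose number is bounded in terms of the rank of $C$.

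If $C\subset K$, then the immersion $\G(C)\to\G(K)$ takes nodes to nodes, and so
takes arcs to concatenations of arcs. Two vertices of $\G(C)$ are {\em
$K$-equivalent} if they have the same image. We say that $K$ {\em pairs} a set
$\Omega$ of vertices if $\Omega\ne\emptyset$ and each member of $\Omega$ is
$K$-equivalent to another member.

Call $C$ {\em closed} if every subgroup properly containing it has larger rank.
(The term used in \cite{JZ} is {\em strictly compressed}.)

\begin{lemma}\label{hull}
Every finitely generated $H\subset\Phi$ lies in a closed subgroup $C$ such that
$\G(H)\to\G(C)$ is onto.
\end{lemma}

\begin{proof}
Consider the subgroups $C\supset H$ of least rank. The image of $\G(H)$ in
$\G(C)$ carries a free factor of $C$ containing $H$, so it is all of $\G(C)$.
Hence there are only finitely many such $C$, and a maximal one is closed.
\end{proof}

Let $\mathcal D$ be Linnell's division ring containing $\Q\Phi$ \cite{Li}, and
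write $I_H$ for the augmentation ideal of $\Q H$. Let $V_H$ be the right
$\mathcal D$-subspace of $I_\Phi\otimes_{\Q\Phi}\mathcal D$ spanned by the
elements $h-1$ with $h\in H$. Then $\dim V_H\le\operatorname{rk}H$ and
$V_{\<H,K\>}=V_H+V_K$. The following is the only deep result used in the proof
of Theorem \ref{main}. We state it for right modules.

\begin{theorem}[{\cite[Theorem 1.1 and Corollary 1.4]{JZ}}]\label{jz}
If $C$ is closed, then the natural map
$$I_\Phi/I_C\Q\Phi\ \longrightarrow\
(I_\Phi/I_C\Q\Phi)\otimes_{\Q\Phi}\mathcal D=V_\Phi/V_C$$
is injective.
\end{theorem}

\begin{lemma}\label{two}
Let $C$ be closed, and let $K$ and $K'$ be finitely generated subgroups
containing $C$, with $V_K\cap V_{K'}=V_C$. Then no set of vertices of $\G(C)$ is
paired by both $K$ and $K'$.
\end{lemma}

\begin{proof}
Suppose that both pair $\Omega$. Consider the functions $\omega:\Omega\to\Q$
that sum to zero on each $K$-class and on each $K'$-class. This imposes at most
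$|\Omega|$ linear conditions. They are dependent, since each of the two
families implies that the total sum is zero. So there is a solution
$\omega\ne0$.

Regard $\omega$ as an element of $\Q[C\backslash\Phi]=\Q\Phi/I_C\Q\Phi$. It lies
in the images of both $I_K\Q\Phi$ and $I_{K'}\Q\Phi$. Its image in $V_\Phi/V_C$
therefore lies in $(V_K\cap V_{K'})/V_C=0$, contrary to Theorem \ref{jz}.
\end{proof}

\section{Frames}\label{frames}

Fix $F$, $\phi$ and $\cQ$ as in Theorem \ref{main}, and a basis $\{a\}\cup X$ of
$F$. An {\em $F$-group} is a countable free group $E=F\ast F(Z)$ with an
extension of $\phi$ to a map $E\to Q$, which we still call $\phi$. Formulae are
interpreted in $(E,\phi,\cQ)$. Put $E^\infty=E\ast F(z_1,z_2,\dots)$, with
$\phi(z_i)=1$.

Since $\phi(F)=Q$, any free generator outside $F$ can be moved into $\ker\phi$
by multiplying it by an element of $F$. This gives the following fact.
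\begin{equation}\label{ff}
\parbox{0.85\textwidth}{If the $F$-group $P$ is a free factor of the $F$-group
$P'$, then there is a $\phi$-preserving isomorphism $P^\infty\to P'^\infty$ that
is the identity on $P$.}
\end{equation}

\medskip\noindent{\bf Conventions.}
Until the end of section \ref{approx} we work in a non-principal ultrapower,
indexed by $\N$, of a universe of sets containing these data (see \cite{CK}).
Groups, subgroups, words, graphs and exponents are internal, generation is
meant internally, and $F$, $\cQ$ denote their own ultrapowers. The word {\em
finite} keeps its ordinary meaning. Thus a subgroup of finite rank is given by
a sequence of subgroups of bounded rank. Its Stallings graph has finitely many
arcs, which may have hyperfinite length. The results of section \ref{closed}
remain true by {\L}o\'s's theorem, and the ultrapower is $\aleph_1$-saturated.

\medskip
Given an $F$-group $E=F\ast F(Z)$, let $\Phi$ be the free group on
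$X\cup Z\cup Y$, where $Y=\{y_j:j\ge1\}$, and put $y_{-j}=y_j^{-1}$. Define
$\pi:\Phi\to E$ by $\pi(y_j)=a^j$, fixing $X\cup Z$. For $g\in E$, let
$\lambda(g)\in\Phi$ be obtained from the reduced word for $g$ by replacing each
maximal power $a^j$ by $y_j$. Then $\pi\lambda(g)=g$. We call the words
$\lambda(g)$ {\em plain}. They are the reduced words with no two consecutive
letters in $Y^{\pm1}$, so subwords and inverses of plain words are plain.

\medskip\noindent{\bf Definition.}
A {\em frame} is a subgroup $\L\subset\Phi$ of finite rank that contains $X$ and
$y_1$, and is such that every arc of $\G(\L)$ has a plain label.

\begin{lemma}\label{basic}
Finitely many plain words, together with $X$ and $y_1$, generate a frame. Two
frames generate a frame. If $C$ is a frame and $K\supset C$ has finite rank,
then the image of $\G(C)$ in $\G(K)$ is the graph of a frame.
\end{lemma}

\begin{proof}
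In each case the graph in question is covered by paths that have plain labels
and that begin and end at nodes. Each arc is part of one of these paths.
\end{proof}

So the frames form a directed set. By {\em all large frames} we mean all those
containing some fixed frame.

Let $\L\subset\Phi$ contain $X$ and $y_1$ and have finite or hyperfinite rank.
Put $Y(\L)=Y\cap\L$. The letters of $X\cup Y(\L)$ label loops at the base of
$\G(\L)$. We call these arcs {\em thin} and the others {\em thick}. The thin
loops are part of a basis of $\L$, so $Y(\L)$ is finite when $\L$ is a frame.

Let $\ov\L$ be the quotient of $\L$ by the relations $y_j=y_1^j$ for
$y_j\in Y(\L)$. Identifying $y_1$ with $a$, we obtain an $F$-group, whose map to
$Q$ is induced by $\phi\pi$. An inclusion $\L\subset\L'$ induces a homomorphism
$\ov\L\to\ov{\L'}$. We use the same symbol for an element of $\L$ and for its
images in these groups.

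\begin{lemma}\label{prod}
For each frame $\L$ and finite $\rho$ there is a frame $\L'\supset\L$ with the
following property. If $v$ is a product of at most $\rho$ plain words belonging
to $\L$, then $\lambda\pi(v)$ belongs to $\L'$ and equals $v$ in $\ov{\L'}$.
\end{lemma}

\begin{proof}
By iteration it is enough to treat $\rho=2$. Let $J$ be the finite set of
$j$, of either sign, such that $y_j$ is the first or last letter of an oriented
arc of $\G(\L)$. Let $\L'$ be generated by the labels of the arcs, the $y_j$ with
$j\in J$, and the $y_{i+j}$ with $i,j\in J$ and $i+j\ne0$.

The reduced form of $v$ is a concatenation $v_1v_2$ of plain words. If it is not
plain, then $v_1$ ends with some $y_i$ and $v_2$ begins with some $y_j$, where
$i+j\neq0$. As arcs have plain labels, these two letters meet at a node of
$\G(\L)$. So $v_1,v_2\in\L'$ and $i,j\in J$. Now
$\lambda\pi(v)=v_1y_i^{-1}y_{i+j}y_j^{-1}v_2$, which has the required
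properties.
\end{proof}

The next result says that the type of a tuple is the limit of its types in
frames.

\begin{theorem}\label{app}
Let $\theta$ be a formula, $E$ an $F$-group, and $c$, $q$ finite tuples from $E$
and $\cQ$. Then for all large frames $\L$ we have $\lambda(c)\subset\L$ and
$$E\models\theta(c,q)\iff\ov\L^{\,\infty}\models\theta(\lambda(c),q).$$
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}, assuming Theorem \ref{app}]
Let $c$ and $q$ be standard tuples from $F$ and $\cQ$, and let $E$ be the
ultrapower of $F$ or of $F\ast F'$. A large frame $\L$ contains the finitely many
letters of $\lambda(c)$, so the image of $\lambda(c)$ in $\ov\L$ is $c\subset F$.
By Theorem \ref{app} and (\ref{ff}), $\theta(c,q)$ holds in $E$ if and only if it
holds in $F^\infty$. The latter condition is the same for both choices of $E$.
\end{proof}

\section{Peeling}\label{peel}

Let $C\subset K$ be frames and let $\xi$ be a finite, possibly empty, set of
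plain words in $K$. Form a graph $W$ from $\G(C)$ by adding at the base a loop
labelled by each member of $\xi$, and count these loops as thick arcs. We say
that $(C,\xi)$ {\em peels off} $K$ if
\begin{itemize}
\item the map $W\to\G(K)$ is injective on nodes, and
\item the thick arcs of $W$ can be listed as $e_1,\dots,e_r$ so that each $e_i$
crosses some thick arc $d_i$ of $\G(K)$ exactly once, and no $e_j$ with $j>i$
crosses $d_i$.
\end{itemize}
When $\xi$ is empty we say that $C$ peels off $K$.

\begin{lemma}\label{split1}
Suppose that $(C,\xi)$ peels off $K$, and let $R=Y(K)\setminus Y(C)$. Then there
is a finite set $x\subset K$ such that
$$K=C\ast F(R)\ast F(\xi)\ast F(x),\qquad\text{and so}\qquad
\ov K=\ov C\ast F(\xi)\ast F(x).$$
Moreover, there are a frame $K_1$ and a finite $\rho$ with the following
property. Each plain $\beta\in K$ can be written as a word in the elements of
$C$, $R$, $\xi$ and $x$, every subword of which represents a product of at most
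$\rho$ plain words belonging to $K_1$.
\end{lemma}

\begin{proof}
Write the image of $e_i$ as $p_id_iq_i$. The paths $p_i$ and $q_i$ cross no $d_j$
with $j\le i$. Form a graph $\G'$ from $\G(K)$ by deleting the $d_i$ and attaching
the $e_i$, each joining the images of its endpoints. The natural map
$\G'\to\G(K)$ is a homotopy equivalence. Its inverse is given by making the
substitutions $d_i\mapsto p_i^{-1}e_iq_i^{-1}$ in turn, for $i=1,\dots,r$. Now $W$
is a subgraph of $\G'$. Extending a maximal tree of $W$ to one of $\G'$, we obtain
the decomposition of $K$.

Let $K_1$ be generated by the labels of the arcs of $\G(K)$. Apply the
substitutions to the path $\beta$, without cancelling. Each node created at the
$i$th substitution is joined to a previous node of the path by a subpath of
$p_i$ or $q_i$. So after $r$ steps, every initial segment ending at a node
represents an initial segment of $\beta$ times at most $r$ further plain words in
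$K_1$. Deleting the tree arcs turns the path into a word in our basis. This
changes the value of an initial segment by the label of a path in the tree,
which has a bounded number of arcs. Finally, a subword is the quotient of two
initial segments.
\end{proof}

For the rest of this section, fix an $F$-group $E$ and a finite tuple $c$ in $E$.
Let $\M$ be a countable elementary substructure of the ultrapower that contains
$E$, $c$ and our basic data. Let $\K$ be the set of frames belonging to $\M$.
It is countable and directed. Its closed members are cofinal, by Lemmas
\ref{hull} and \ref{basic}. We shall often use that $\M$ contains anything
definable from finitely many of its elements. For instance, it contains the
nodes and arcs of $\G(C)$ for each $C\in\K$.

\begin{lemma}\label{private}
Let $\L\subset\Phi$ be any subgroup of finite rank. For all large closed
$C\in\K$, the subgroup $K=\<\L,C\>$ has the following properties.
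\begin{enumerate}
\item[(a)] Distinct nodes of $\G(C)$ are not $K$-equivalent.
\item[(b)] Let $\mathcal A$ be a set of arcs of $\G(C)$, at least one of which
has an interior vertex. Then some interior vertex of an arc in $\mathcal A$ is
$K$-equivalent neither to a node nor to any other interior vertex of an arc in
$\mathcal A$.
\end{enumerate}
\end{lemma}

\begin{proof}
The number $\dim(V_\L+V_C)/V_C$ is finite and does not increase with $C$. So it
is constant on the members of $\K$ containing some $C_0$. If
$C_0\subset C\subset K'$ are in $\K$, it follows that
$(V_\L+V_C)\cap V_{K'}=V_C$.

Let $C\supset C_0$ be closed. We claim that $K$ pairs no set $\Omega\in\M$ of
vertices of $\G(C)$. Suppose that it does. The image of $\G(C)$ in $\G(K)$ is the
graph of a frame that contains $C$ and pairs $\Omega$; let $m$ be its rank. The
existence of a frame of rank $m$ that contains $C$ and pairs $\Omega$ is a
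first-order statement with parameters in $\M$. So there is such a frame
$K'\in\K$. Then $V_K\cap V_{K'}=V_C$, contrary to Lemma \ref{two}.

Applying the claim to a set of two nodes gives (a). If (b) fails, then $K$ pairs
the set consisting of the interior vertices in question and the nodes
$K$-equivalent to them. This set lies in $\M$, because there are only finitely
many arcs and nodes.
\end{proof}

We shall need to transport $\K$ to a second $F$-group. Let $\L_*\subset\Phi$ be a
subgroup of finite or hyperfinite rank that contains every member of $\K$. Let
$Z^\sharp$ consist of one letter for each thick arc of $\G(\L_*)$, together with
$z_1,z_2,\dots$. Put $E^\sharp=F\ast F(Z^\sharp)$, and let $\Phi^\sharp$ be the free
group on $X\cup Z^\sharp\cup Y$.

Define $h:\Phi^\sharp\to\Phi$ by fixing $X\cup Y$, sending each arc to its label,
and killing the $z_i$. Make $E^\sharp$ an $F$-group by means of $\phi\pi h$.
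Rewriting closed paths as words in the arcs defines a homomorphism
$\sigma:\L_*\to\Phi^\sharp$, with $h\sigma=\mathrm{id}$, which takes plain words
to plain words. The map $\pi\sigma$ identifies $\ov{\L_*}$ with a free factor of
$E^\sharp$, and extends to an isomorphism of $F$-groups
\begin{equation}\label{iso}
\ov{\L_*}^{\,\infty}\cong E^\sharp .
\end{equation}
For $C\in\K$, the graph $\G(\sigma C)$ is obtained from $\G(C)$ by rewriting each
arc as a path in the arcs of $\G(\L_*)$. So $\sigma C$ is a frame with the same
nodes and the same thin arcs as $C$. We identify $\ov{\sigma C}$ with $\ov C$.

\begin{lemma}\label{peels}
Let $M\subset\Phi$ and $\L\subset\Phi^\sharp$ be frames. For all large closed
$C\in\K$, the frame $C$ peels off $\<M,C\>$, and $\sigma C$ peels off
$\<\L,\sigma C\>$.
\end{lemma}

\begin{proof}
We prove the second assertion. The first follows by the same argument, with $h$
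and $\sigma$ replaced by the identity. Apply Lemma \ref{private} to $h(\L)$, and
put $K=\<h(\L),C\>$ and $K^\sharp=\<\L,\sigma C\>$. The vertices of $\G(\sigma C)$
form a subset of those of $\G(C)$, and $K^\sharp$-equivalent vertices are
$K$-equivalent. So nodes inject, by (a).

It suffices to show that for each non-empty set $\mathcal A$ of thick arcs, some
thick arc of $\G(K^\sharp)$ is crossed exactly once by the members of
$\mathcal A$ taken together. The required list is then built by removing one arc
at a time. If all the arcs in $\mathcal A$ have length one in $\G(C)$, this
follows from injectivity on nodes.

Otherwise take a vertex $v$ as in (b), and an edge $\epsilon$ of $\G(\sigma C)$
whose $h$-image passes through $v$. If $\epsilon$ mapped to a thin loop of
$\G(K^\sharp)$, then $v$ would be $K$-equivalent to the base. Suppose that another
edge $\epsilon'$ in $\mathcal A$ had the same image as $\epsilon$. Then
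$h(\epsilon)$ and $h(\epsilon')$ would be paths in $\G(C)$ with the same label and
with distinct, $K$-equivalent initial vertices. The vertex of $h(\epsilon')$
corresponding to $v$ would be distinct from $v$ and $K$-equivalent to it. Both
possibilities contradict (b). So the arc containing the image of $\epsilon$ is
as required.
\end{proof}

\section{The approximation theorem}\label{approx}

We prove Theorem \ref{app} by induction on $\theta$, for all $E$ at once.

An equation that holds in $E$ holds in all large $\ov\L$, by Lemma \ref{prod}.
One that holds in $\ov\L$ holds in $E$, as we see by applying $\pi$. Values of
$\phi$ are preserved. This deals with atomic formulae, and Boolean combinations
follow because the frames are directed.

It remains to consider $\theta=\exists v\,\exists u\,\theta'$, where $v$ ranges
over the group and $u$ over $\cQ$. (Either variable may be a dummy.) If
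$\theta(c,q)$ holds in $E$, then the inductive hypothesis, applied to a witness,
shows that $\theta(\lambda(c),q)$ holds in $\ov\L^{\,\infty}$ for all large $\L$.
So we assume that $\theta(\lambda(c),q)$ holds in $\ov\L^{\,\infty}$ for a cofinal
set of frames $\L$, and we must find a witness in $E$.

\medskip\noindent{\em Step 1: a witness in $E^\sharp$.}
Take $\M$ and $\K$ as in section \ref{peel}. As $\K$ is countable, saturation
gives a subgroup $\L_*$ of finite or hyperfinite rank that contains every member
of $\K$ and satisfies $\ov{\L_*}^{\,\infty}\models\theta(\lambda(c),q)$. Use it to
define $E^\sharp$, $h$ and $\sigma$. Put $c^\sharp=\pi\sigma\lambda(c)$, so that
$\lambda(c^\sharp)=\sigma\lambda(c)$.

By (\ref{iso}) there are $\beta\in E^\sharp$ and $q'\in\cQ$ for which
$\theta'(c^\sharp,\beta,q,q')$ holds in $E^\sharp$. By the inductive hypothesis
there is a frame $\L_0\subset\Phi^\sharp$, containing $\sigma\lambda(c)$ and
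$\lambda(\beta)$, such that
$$\ov\L^{\,\infty}\models\theta'(\sigma\lambda(c),\lambda(\beta),q,q')
\quad\text{for all frames }\L\supset\L_0 .$$

\medskip\noindent{\em Step 2: separating the witness from $c$.}
By Lemma \ref{peels} there is $C_0\in\K$, containing $\lambda(c)$, such that
$\sigma C$ peels off $\<\L_0,\sigma C\>$ for every closed $C\in\K$ containing
$C_0$. Among these choose $C$ so that the set $x$ of Lemma \ref{split1} is as
small as possible. Put
$$K=\<\L_0,\sigma C\>=\sigma C\ast F(R)\ast F(x),$$
and let $w$ be the word for $\lambda(\beta)$ provided by that lemma. It defines an
element of $\ov C\ast F(x)$.

Let $C'\in\K$ be closed and contain $C$, and put $K'=\<\L_0,\sigma C'\>$. Then
$\ov{K'}$ is generated by $\ov{C'}$ and $x$. By the choice of $C$, its rank is at
least $\operatorname{rk}\ov{C'}+|x|$. So $\ov{K'}=\ov{C'}\ast F(x)$, and
\begin{equation}\label{star}
\big(\ov{C'}\ast F(x)\big)^\infty\models\theta'(\lambda(c),w,q,q')
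\quad\text{for all closed $C'\in\K$ containing $C$.}
\end{equation}
We wish to substitute elements of $E$ for the letters $x$. To control
cancellation we first rewrite the coefficients of $w$.

\medskip\noindent{\em Step 3: making the coefficients plain.}
For a finite set $T\subset Y$ containing $y_1$, let $\Phi_T$ be the quotient of
$\Phi$ by the relations $y_j=y_1^j$ for $y_j\in T$. It is free on
$\{a\}\cup X\cup Z\cup(Y\setminus T)$. Define $\Phi^\sharp_T$ similarly. A plain
word stays reduced when each $y_j\in T$ is replaced by $a^j$, and it can be
recovered from the result. Call the words obtained in this way {\em
$T$-plain}. By Lemmas \ref{split1} and \ref{prod} there is a finite
$T\supset Y(K)$ such that
\begin{equation}\label{subw}
\text{every subword of $w$ represents a $T$-plain word in $\Phi^\sharp_T$.}
\end{equation}

Let $T_0=T\cap\M$. Let $C_1\in\K$ be generated by the labels of the arcs of
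$\G(C)$, and let $H$ be its image in $\Phi_{T_0}$. Then $H$ has finite rank,
contains $F$, and belongs to $\M$. In each arc of $\G(H)$ whose label is not in
$F$, take the segment from the first to the last letter outside $\{a\}\cup X$.
Each of these segments is crossed by the image of a generator of $C_1$, so its
label is $T_0$-plain. Let $u_1,\dots,u_p\in\M$ be the corresponding plain words
in $\Phi$. Reading closed paths in $\G(H)$, we give each $\kappa\in H$ a {\em
block form}
$$f_0\,u_{i_1}^{\pm1}f_1\cdots u_{i_k}^{\pm1}f_k\qquad(f_j\in F),$$
which spells the reduced word for $\kappa$ in $\Phi_{T_0}$. Passing to the block
form is a homomorphism from $H$ to the free product of $F$ with the free group on
the symbols $u_i$.

Let $C_2\in\K$ be generated by $X$, $T_0$, the $u_i$, and their first and last
letters. Each generator of $C_1$ is a concatenation of words $u_i^{\pm1}$ and
letters from $(X\cup T_0)^{\pm1}$, so $C\subset C_1\subset C_2$. Evaluating block
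forms gives homomorphisms
$$H\to\ov{C_2}\qquad\text{and}\qquad\iota:H\to\Phi^\sharp_T,$$
where for $\iota$ we replace $u_i$ by $\sigma(u_i)$. Their composites with
$C_1\to H$ are the natural map and the map induced by $\sigma$, as one checks on
the generators of $C_1$.

The end letters of the $u_i$ belong to $\M$ and not to $(X\cup T_0)^{\pm1}$, so
they do not belong to $(X\cup T)^{\pm1}$. They label loops in $\G(\L_*)$. Hence
$\sigma(u_i)$ begins and ends with their $\sigma$-images. The map $\sigma$ is
injective on these letters, fixes those in $Y^{\pm1}$, and sends the others into
$(Z^\sharp)^{\pm1}$. It follows that the block form of $\kappa$, with
$\sigma(u_i)$ in place of $u_i$, spells the {\em reduced} word for
$\iota(\kappa)$.

Now map $w$ to $H\ast F(x)$, sending $y_j\in R$ to $a^j$, and write the normal
form of the image as
$$\kappa_0\,x_1^{\pm1}\kappa_1\cdots x_l^{\pm1}\kappa_l\qquad
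(\kappa_i\in H,\ x_i\in x).$$
Each $\kappa_i$ is the image of a subword of $w$, so $\iota(\kappa_i)$ is
$T$-plain by (\ref{subw}). In terms of the block form of $\kappa_i$, this says
two things. Every maximal power of $a$ in the $f_j$ corresponds to a letter of
$T^{\pm1}$. And no letter of $Y^{\pm1}$ at the end of a block is adjacent to
$a^{\pm1}$ or to another letter of $Y^{\pm1}$. Therefore
$$\gamma_i=\lambda(f_0)\,u_{i_1}^{\pm1}\lambda(f_1)\cdots
u_{i_k}^{\pm1}\lambda(f_k)$$
is a plain word in $\Phi$. It belongs to the frame $C_3=\<C_2,T\>$, it represents
the image of $\kappa_i$ in $\ov{C_3}$, and it is non-empty if $\kappa_i\ne1$. In
$\ov{C_3}\ast F(x)$ we thus have
\begin{equation}\label{nf}
w=\gamma_0\,x_1^{\pm1}\gamma_1\cdots x_l^{\pm1}\gamma_l ,
\end{equation}
and $\gamma_i$ is non-empty whenever it stands between mutually inverse letters.

\medskip\noindent{\em Step 4: the witness in $E$.}
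For each $t\in x$ we construct a plain word $g_t=y_{m_t}\xi_t\,y_{n_t}$ with
$\phi\pi(g_t)=\phi(t)$.

The $\gamma_i$ lie in one frame, so there are only finitely many possibilities
for their end letters. Let $N$ bound $|j|$ for the $y_j$ among these. Choose the
$2|x|$ exponents $m_t,n_t$ to exceed $N$ and to differ pairwise by more than $N$.

Next we use the hypothesis $\ker\phi\neq1$. Conjugating by a large power of a
letter of $X$, we find $r\in\ker\phi$ that begins and ends with letters of
$X^{\pm1}$. Choose $f_t\in F$ with $\phi(a^{m_t}f_ta^{n_t})=\phi(t)$. We may assume
that $f_t$ also begins and ends with letters of $X^{\pm1}$, after replacing it by
$ra^jra^{-j}f_ta^{2j}ra^{-2j}r$ for a large $j$. Put
$$\xi_t=\lambda(r\,a^{j_1}r\,a^{j_2}\cdots r\,a^{j_\nu}f_t),$$
where $\nu$ is infinite and $j_1+\dots+j_\nu=0$. Choose the $|j_i|$ to be
distinct, also as $t$ varies, and to exceed every exponent occurring in $r$, in
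the $f_t$, or in the graph of a member of $\K$. This is possible by saturation.
Then $\phi\pi(g_t)=\phi(t)$.

Let $b\in E$ be the image under $\pi$ of the word (\ref{nf}), with $g_t$
substituted for each $t$. We compute $\lambda(b)$. Between consecutive words
$\xi_t^{\pm1}$ stands a product $y_s\gamma_iy_{s'}$, where $|s|$ and $|s'|$ are
among the $m_t,n_t$. Put $\gamma_i'=\lambda\pi(y_s\gamma_iy_{s'})$, omitting the
missing outer letter when $i=0$ or $i=l$.

We claim that $\gamma'_i$ has a letter of $Y^{\pm1}$ at each end that adjoins some
$\xi_t^{\pm1}$. As $|s|,|s'|>N$, this is clear unless $0<i<l$ and
$\pi(\gamma_i)=a^m$, with $|m|\le N$. In that case $s+m+s'=0$ would force $s=-s'$
and $m=0$. But then $\gamma_i$ would be empty and would stand between mutually
inverse letters, which we have excluded.

The $\xi_t$ begin and end with letters of $X^{\pm1}$, so
$$\lambda(b)=\gamma_0'\,\xi_{x_1}^{\pm1}\gamma'_1\cdots\xi_{x_l}^{\pm1}\gamma_l' .$$
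By Lemma \ref{prod} there is a frame $M$, containing $C_3$, the $y_{m_t}$, the
$y_{n_t}$, the $\xi_t$ and all the $\gamma_i'$, such that
$\gamma_i'=y_s\gamma_iy_{s'}$ in $\ov M$ for every $i$. Hence $\lambda(b)\in M$,
and in $\ov M$ it equals the result of substituting the $g_t$ into $w$.

\medskip\noindent{\em Step 5: verification.}
Apply the inductive hypothesis to $\theta'(c,b,q,q')$ in $E$, and enlarge $M$ so
that its conclusion holds for every frame containing $M$. By Lemma \ref{peels}
there is a closed $C'\in\K$, containing $C_2$, that peels off $M'=\<M,C'\>$.

Each $\xi_t$ contains infinitely many letters $y_{j_i}$ that occur once in
$\xi_t$, in no other member of $\xi=\{\xi_t\}$, and nowhere in $\G(C')$. Since
$Y(M')$ is finite, one of these letters lies on a thick arc of $\G(M')$. So
$(C',\xi)$ peels off $M'$: we put the loops $\xi_t$ at the head of the list.

By Lemma \ref{split1}, $\ov{C'}\ast F(\xi)$ is a free factor of $\ov{M'}$. In
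$\ov{M'}$ we have $g_t=a^{m_t}\xi_ta^{n_t}$. Thus $t\mapsto g_t$ defines a
$\phi$-preserving isomorphism from $\ov{C'}\ast F(x)$ onto this free factor. It
fixes $\lambda(c)$ and takes $w$ to $\lambda(b)$. By (\ref{star}) and (\ref{ff}),
$$\ov{M'}^{\,\infty}\models\theta'(\lambda(c),\lambda(b),q,q').$$
By the choice of $M$, it follows that $E\models\theta'(c,b,q,q')$. This completes
the proof of Theorem \ref{app}, and so of Theorem \ref{main}. \hfill$\square$

\section{Elementary extensions of subdirect products}\label{sub}

From now on all groups are ordinary ones.

\begin{proof}[Proof of Theorem \ref{ext}]
The subgroup $L=S\cap F$ is normal in $F$. Let $\phi:F\to Q=F/L$ be the quotient
map, and let $\phi^+$ be its composite with the retraction. Take $\cQ=Q\sqcup H$.
The language then names the multiplication of $H$ and the relation
$\{(\phi(f),h):(f,h)\in S\}$. A pair $(f,h)$ lies in $S$ if and only if
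$(\phi(f),h)$ satisfies this relation. The same formula defines the preimage
$S^+$ in $(F\ast F',\phi^+,\cQ)$. So every formula about $S$, with parameters in
$S$, translates into one to which Theorem \ref{main} applies. This proves the
first assertion.

Now let $S$ be a finitely generated subgroup of a direct product of finitely many
free groups. Replace each factor by the projection of $S$, and discard, one at a
time, any factors that meet $S$ trivially. This exhibits $S$ as a full subdirect
product of free groups of finite rank. If $S$ is non-abelian, then so is some
factor $F$. Take $F'$ of rank $k$, and the retraction that kills $F'$. Its kernel
is generated by the $F$-conjugates of $F'$, so $S^+$ is generated by $S$ and $F'$.
Moreover $S^+$ maps onto $S\times\Z^k$. The first Betti numbers of these
elementary extensions are therefore unbounded.
\end{proof}

In the reduction just made, a cyclic factor would give $S$ a non-trivial centre.
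This justifies the remark following Theorem \ref{class}.

\begin{proof}[Proof of the first assertion of Theorem \ref{class}]
Identify the data, so that we have epimorphisms $\phi_i:F_i\to Q_i$ and
$\phi_i':F_i'\to Q_i$, and $S$, $S'$ are the preimages of one subgroup $\ov S$.
Let $S^+$ be the preimage of $\ov S$ in $\prod_i(F_i\ast F_i')$ under the maps
$\phi_i\ast\phi_i'$. Each of these maps is the composite of $\phi_i$ with a
retraction onto $F_i$. Applying Theorem \ref{ext} to one factor at a time, we see
that $S$ is an elementary subgroup of $S^+$. By symmetry, so is $S'$.
\end{proof}

\section{Recovering the quotients}\label{rec}

For the converse we show that finite generation in $Q$ can be expressed in
$(F,\phi)$. The formula is suggested by Artin's action of the braid group on a
free group.

\begin{lemma}\label{gen}
Let $\phi:F\to Q$ be as in Theorem \ref{main} and let $q,q_1,\dots,q_m\in Q$. Put
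$q_0=1$. Then $q\in\<q_1,\dots,q_m\>$ if and only if, for all
$x_0,\dots,x_m\in F$ with $\phi(x_i)=q_i$, there are $g_0,\dots,g_m\in F$ such that
$$\prod_{i=0}^m g_ix_ig_i^{-1}=\prod_{i=0}^m x_i\qquad\text{and}\qquad
\phi(g_0)=q .$$
\end{lemma}

\begin{proof}
Write $z_i=g_ix_ig_i^{-1}$ and $P_i=z_0z_1\cdots z_i$, with $P_{-1}=1$.

Suppose that we have a solution of the first equation in which $\phi(z_j)=q_j$
for all $j$, such as $g_0=\dots=g_m=1$. Conjugate $z_0,\dots,z_i$ by
$P_i^{\pm1}$, and then conjugate the new $z_1,\dots,z_i$ by
$(z_1\cdots z_i)^{\mp1}$. The result is another such solution, and $\phi(g_0)$ has
been multiplied on the left by $(q_1\cdots q_i)^{\pm1}$. So $\phi(g_0)$ can be
made equal to any element of $\<q_1,\dots,q_m\>$.

Conversely, suppose that the stated condition holds. By Theorem \ref{main} it
also holds in $G=F\ast F(x_0,\dots,x_m)$, where the $x_i$ are now new generators
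and $\phi(x_i)=q_i$. Take a solution there. Let $\partial$ be the Fox derivative
with respect to a basis letter of $F$. Differentiating the equation gives
$$\sum_{i=0}^m(P_{i-1}-P_i)\,\partial g_i=0 .$$
The $z_i$ are independent in homology, so the $P_i$ with $i\geq0$ freely generate
a subgroup of $G$. The elements $P_i-1$, and hence the elements $P_{i-1}-P_i$,
are therefore right linearly independent over $\Z G$. So $\partial g_0=0$ for each
such $\partial$. Thus $g_0\in\<x_0,\dots,x_m\>$, and $q\in\<q_1,\dots,q_m\>$.
\end{proof}

\begin{proof}[Proof of the converse in Theorem \ref{class}]
Let $S\subset F_1\times\dots\times F_n$. Define a {\em $k$-system} in $S$ to be a
list of $k$ non-commuting pairs $u_i,v_i$ such that elements of different pairs
commute. Each $L_i$ is non-abelian, so $n$-systems exist. In any $k$-system, each
pair fails to commute in some coordinate. The other pairs are trivial in that
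coordinate, because a non-abelian subgroup of a free group has trivial
centraliser. So $k\le n$. If $k=n$, then after reordering we have
$u_i,v_i\in L_i$.

It follows that the theory of $S$ determines $n$. Given an $n$-system, the kernel
of $S\to F_i$ is the centraliser of the $i$th pair, and $L_i$ is the centraliser
of the other pairs. So the maps $S\to F_i\to Q_i$ are interpretable from any
$n$-system, by formulae depending only on $n$.

Suppose that $S$ and $S'$ are elementarily equivalent. In case (i), the $Q_i$ are
finitely generated and virtually nilpotent \cite{BM}. So in both cases they are
finitely presented and $\ov S$ is finitely generated. Choose
$s_1,\dots,s_m\in S$ whose images generate $\ov S$, and a finite presentation of
each $Q_i$ on the images of the $s_j$. By Lemma \ref{gen}, there is a sentence
expressing the following.
\begin{quote}
There are an $n$-system and elements $s_1,\dots,s_m$ whose images in the $i$th
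quotient generate it and satisfy the chosen relations for $Q_i$, for every $i$.
\end{quote}
This sentence holds in $S$, and hence in $S'$. After reordering the factors of
$S'$, we obtain epimorphisms $Q_i\to Q_i'$ whose product $\alpha$ satisfies
$\alpha(\ov S)\subset\ov{S'}$. By symmetry there is an epimorphism
$\alpha':\prod Q_i'\to\prod Q_i$, of the same form up to a permutation of the
factors, with $\alpha'(\ov{S'})\subset\ov S$.

In case (ii), we have epimorphisms $Q\to Q'\to Q$. As $Q$ is Hopfian, $Q\cong Q'$.
The data of a fibre product are determined by this one group.

In case (i), the group $\prod Q_i$ satisfies the ascending chain condition on
subgroups, and so is Hopfian. Hence $\tau=\alpha'\alpha$ is an automorphism, and
$\alpha$, $\alpha'$ are isomorphisms. The chain
$\ov S\subset\tau^{-1}(\ov S)\subset\tau^{-2}(\ov S)\subset\cdots$ stabilises, so
$\tau(\ov S)=\ov S$. Therefore $\alpha(\ov S)=\ov{S'}$, and $\alpha$ is an
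isomorphism of quotient data.
\end{proof}

\end{document}
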